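\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\hk}{\hat\kappa}
\newcommand{\eps}{\varepsilon}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Prescribed Weingarten curvature between barriers]{Compact hypersurfaces with prescribed Weingarten curvature between barriers, and the critical dimension $n=k+5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weingarten curvature, $\sigma_k$, barriers, stability, curvature estimates}
\subjclass[2020]{Primary 53C42, Secondary 35J60}

\begin{abstract}
We study the equation $\sigma_k(\kappa)=\psi(X)$ for closed $k$-convex hypersurfaces in $\R^{n+1}$, $2\le k\le n$, assuming only that there are an inner and an outer barrier. No starshapedness, convexity or monotonicity of $\psi$ is required. A smooth embedded solution exists between the barriers if $n\le k+4$, and also if $n=k+5$ and $k\ge7$. For every $n\ge k+6$ we construct smooth data for which no such solution exists. The existence proof rests on a global curvature estimate for stable solutions.
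\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma^n$ be a closed hypersurface in $\R^{n+1}$, with outward unit normal $\nu$ and principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$. We consider the equation
\begin{equation}\label{eq}
\sigma_k(\kappa(X))=\psi(X),\qquad X\in\Sigma,
\end{equation}
where $\sigma_k$ is the $k$-th elementary symmetric function and $\psi>0$ is given. The equation is elliptic when $\Sigma$ is $k$-convex, that is, when $\kappa\in\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

The classical existence theorems are due to Bakelman--Kantor \cite{BK} and Treibergs--Wei \cite{TW} for $k=1$, to Oliker \cite{Ol} for $k=n$, and to Caffarelli--Nirenberg--Spruck \cite{CNS} for general $k$. Right hand sides depending also on $\nu$ were treated by Guan--Ren--Wang \cite{GRW} and Ren--Wang \cite{RW}, in warped products by Chen--Li--Wang \cite{CLW}, and recently for $k\ge n/2$ by Yan \cite{Yan}; see also Yang \cite{Yang}. In this theory, $k$-convex solutions are obtained from two hypotheses. Two concentric spheres must be barriers, and $\p_\rho(\rho^k\psi)\le0$ must hold between them, where $\rho=|X|$. These are conditions (a), (b) and condition (c) of \cite[Theorem 1.1]{CLW}. The second hypothesis keeps the solution uniformly starshaped, and the curvature estimates depend on the resulting lower bound for the support function.

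It is natural to ask whether barriers alone suffice. This is understood at the two ends of the scale. For $k=n$ solutions are convex, and the answer is yes by Delano\"e \cite{De} and Gerhardt \cite{Ge}. For $k=1$ one minimizes a perimeter functional. The minimizer is smooth if $n\le6$, by the work of Simons \cite{Si}, and can be singular if $n\ge7$, by Bombieri--De Giorgi--Giusti \cite{BDG}. For $1<k<n$ one has neither convexity nor the regularity theory of minimal surfaces, and we know of no previous answer. We show that the answer depends on $n-k$.

Set $\sigma_k^+=\sigma_k$ on $\Gamma_k$ and $\sigma_k^+=0$ elsewhere. Let $\emptyset\ne\Omega_-\Subset\Omega_+$ be bounded open subsets of $\R^{n+1}$ with smooth boundaries, and let $\psi$ be smooth and positive on $\overline\Omega_+\setminus\Omega_-$. We call $\p\Omega_\pm$ \emph{barriers} if
\begin{equation}\label{bar}
\sigma_k^+(\kappa)\le\psi\ \text{ on }\p\Omega_-,\qquad
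\sigma_k^+(\kappa)\ge\psi\ \text{ on }\p\Omega_+ .
\end{equation}
The inner barrier need not be $k$-convex. A \emph{solution between the barriers} is a smooth embedded $k$-convex hypersurface $\Sigma=\p\Omega$ satisfying \eqref{eq}, with $\Omega_-\subset\Omega\subset\Omega_+$. A solution is \emph{stable} if
\[
\int_\Sigma\Big(\sum_i\sigma_k^{ii}\kappa_i^2+\p_\nu\psi\Big)\eta^2\le\int_\Sigma\sigma_k^{ij}\eta_i\eta_j\qquad\text{for all }\eta\in C^\infty(\Sigma).
\]
This says that the second variation of $\frac1k\int_\Sigma\sigma_{k-1}-\int_\Omega\psi$ is nonnegative.

Our main results are the following.

\begin{thm}\label{T1}
Let $2\le k\le n$, and assume that
\begin{equation}\label{dim}
n\le k+4,\qquad\text{or}\qquad n=k+5\ \text{ and }\ k\ge7 .
\end{equation}
If \eqref{bar} holds, then there is a stable solution of \eqref{eq} between the barriers.
\end{thm}

In particular, in these dimensions the monotonicity hypothesis of \cite{CNS} is not needed for the existence of a closed solution of \eqref{eq}. For scalar curvature, the theorem applies to all $n\le6$. The solution need not be starshaped or a sphere: if $k<n$, the barriers may be two thin tubes around a knot.

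The restriction on the dimension is necessary.

\begin{thm}\label{T2}
Let $k\ge2$ and $n\ge k+6$. Then there are $\Omega_\pm$ and a smooth positive function $\psi$ satisfying \eqref{bar}, with strict inequalities, such that \eqref{eq} has no solution between the barriers.
\end{thm}

Thus, for $k\ge7$, barriers always enclose a smooth solution if and only if $n\le k+5$. Among all pairs $2\le k\le n$, only five are left undecided: $n=k+5$ with $2\le k\le6$.

Theorem \ref{T1} comes from a curvature estimate in which stability replaces starshapedness. For closed hypersurfaces it reads as follows.

\begin{thm}\label{T3}
Let $2\le k\le n$ satisfy \eqref{dim}, and let $\Sigma\to\R^{n+1}$ be a smooth closed immersed $k$-convex stable solution of \eqref{eq}. Then $\max_\Sigma|\kappa_i|\le C$, where $C$ depends only on $n$, $k$, $\inf\psi$, $\|\psi\|_{C^2}$ and upper bounds for the area and the extrinsic diameter of $\Sigma$.
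\end{thm}

The closest earlier results are the estimates of Schoen--Simon--Yau \cite{SSY} and Schoen--Simon \cite{SS} for stable minimal hypersurfaces. For $k=2$, the threshold $n=7$ appears in the work of Barbosa--do Carmo \cite{BdC} on the stability of cones with zero scalar curvature and $\sigma_3\neq0$.

We approximate the problem by graphs in one more dimension. This idea comes from the capillarity regularization of Schoen--Yau \cite{SY}, as used by Eichmair \cite{Ei}. On these graphs we prove integral estimates in the manner of \cite{SSY}. Two difficulties remain. The linearized operator is not uniformly elliptic, so the usual Sobolev inequality does not apply. Moreover, the integrability obtained can be below the critical exponent of the graphs. We resolve the first difficulty with an inequality for $\int\sigma_{k+1}f$, proved by writing $\sigma_{k+1}$ in terms of Jacobians. We resolve the second by induction on curvature scales. The induction can be started because the graphs are almost cylindrical.

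Section 2 contains the pointwise inequalities. Section 3 gives the integral estimates, and Section 4 the inequality for $\sigma_{k+1}$. The curvature estimate is completed in Section 5. Theorems \ref{T1} and \ref{T2} are proved in Sections 6 and 7.

\section{Preliminaries}

\subsection{Elementary symmetric functions}
Let $\kappa\in\Gamma_k\subset\R^N$ with $\kappa_1\ge\dots\ge\kappa_N$. We write $(\kappa|i)$ for $\kappa$ with the $i$-th entry deleted. Thus $\sigma_k^{ii}=\sigma_{k-1}(\kappa|i)$, and $\sigma_k^{ii,jj}=\sigma_{k-2}(\kappa|ij)$ for $i\ne j$. Put
\begin{gather*}
\cF=\sum_i\sigma_k^{ii}=(N-k+1)\sigma_{k-1},\qquad
\cA=\sum_i\sigma_k^{ii}\kappa_i^2=\sigma_1\sigma_k-(k+1)\sigma_{k+1},\\
\hk_i=\max\{\kappa_i,\kappa_k\},\qquad \Pi=\kappa_1\cdots\kappa_{k-1}\kappa_k^2 .
\end{gather*}

We use the following standard facts; see \cite{Ga,LT1,Wa}. The cone $\Gamma_k$ is convex and is preserved by increasing entries. On it, $(\kappa|i)\in\Gamma_{k-1}$ and $\sigma_k^{1/k}$ is concave. On $\Gamma_{k-1}$, the quotient $\sigma_k/\sigma_{k-1}$ is nondecreasing in each variable. The polynomial $\sigma_k$ does not vanish when all its arguments have positive imaginary part. For $k\ge2$ and $\kappa\in\Gamma_k$,
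\begin{equation}\label{std}
\kappa_k>0,\quad|\kappa_i|\le N\hk_i,\quad \kappa_1-\kappa_N\le\tfrac Nk\kappa_1,\quad
\sigma_k^{11}\kappa_1\ge\tfrac kN\sigma_k,\quad \sigma_{k-1}^{k-1}\ge c\,\kappa_1\sigma_k^{k-2}.
\end{equation}

\begin{lem}\label{alg}
For $\kappa\in\Gamma_k$ we have $\sigma_k^{ii}\ge c\,\Pi/\hk_i^2$. Consequently
\[
|\sigma_{k+1}|\le C\Pi\le C\cA,\qquad \sigma_k^{kk}\ge c\,\cF,\qquad \sigma_k\le C\kappa_k\sigma_{k-1}.
\]
The positive constants depend only on $N$ and $k$.
\end{lem}

\begin{proof}
The case $k=1$ is trivial. For $k\ge2$, induction applied to $(\kappa|1)$ gives $\sigma_k^{11,ii}\ge c\,\Pi/(\kappa_1\hk_i^2)$ for $i\ge2$. Since $-\sigma_k(\kappa|1)<\kappa_1\sigma_k^{11}$,
\[
\sigma_k^{11,kk}\kappa_k^2\le\sum_{i\ge2}\sigma_k^{11,ii}\kappa_i^2=\sigma_1(\kappa|1)\sigma_k^{11}-k\sigma_k(\kappa|1)\le2N\kappa_1\sigma_k^{11}.
\]
This proves the claim for $i=1$. For $i\ge2$ write $\sigma_k^{ii}=\sigma_k^{11}+(\kappa_1-\kappa_i)\sigma_k^{11,ii}$. Keep the first term if $\kappa_i\ge\kappa_1/2$, and the second otherwise. The consequences follow from $|\sigma_m|\le C\hk_1\cdots\hk_m$.
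\end{proof}

\subsection{A concavity inequality}
The next lemma replaces the refined Kato inequality of minimal surface theory. Inequalities of this kind were developed in \cite{GRW,RW}, and for $2k\ge N$ in \cite{Yan}; see also \cite{Yang}. We prove the version we need.

\begin{lem}\label{kato}
Let $2\le k<N$. The following holds with $\delta=\frac12$ if $N\le k+5$, and with some $\delta\in(1,\frac{2k}N]$ if $N<2k$. There is $C=C(N,k)$ such that
\begin{equation}\label{conc}
-\sum_{i\ne j}\sigma_k^{ii,jj}\xi_i\xi_j+2\sum_{i>1}\frac{\sigma_k^{ii}\xi_i^2}{\kappa_1-\kappa_i}
+\frac C{\sigma_k}\Big(\sum_i\sigma_k^{ii}\xi_i\Big)^2\ge\delta\,\frac{\sigma_k^{11}\xi_1^2}{\kappa_1}
\end{equation}
for all $\xi\in\R^N$ and all $\kappa\in\Gamma_k$ with $\kappa_1>\kappa_2$ and $\kappa_1^k\ge C\sigma_k$.
\end{lem}

\begin{proof}
Normalize $\kappa_1=1$, so that $\sigma_k$ may be assumed small. Put
\[
\kappa'=(\kappa|1),\quad S_m=\sigma_m(\kappa'),\quad r=-\frac{S_k}{S_{k-1}},\quad s=\kappa_1-r=\frac{\sigma_k}{S_{k-1}},\quad d=\frac{N-k}k .
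\]
For $i>1$ use the coordinates $y_i=\kappa_i/(1-\kappa_i)$. Dots denote derivatives along the straight line in the variables $(\kappa_1,y)$ with initial velocity $\dot\kappa=\xi$. Since $\ddot\kappa_i=-2\xi_i^2/(1-\kappa_i)$ for $i>1$, the first two terms of \eqref{conc} add up to $-\ddot\sigma_k$.

\smallskip\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{rr}
r+d>0,\qquad \ddot r\ge\frac{2\dot r^2}{r+d}.
\end{equation}
The open set $U=\{y:\ y_i>-1,\ \kappa'\in\Gamma_{k-1}\}$ is preserved by increasing the $y_i$. On it $r$ is nonincreasing in each variable. Since $r(a,\dots,a)=-ad$, we get $r+d>0$. Thus $R=1/(r+d)$ is positive and nondecreasing on $U$. Consider the real polynomial
\begin{align*}
Q(v,y)&=-v\,\sigma_k(-d-1/v,\kappa')\prod_{i>1}(1+y_i)\\
&=(v+R)(r+d)S_{k-1}\prod_{i>1}(1+y_i).
\end{align*}
By the first expression, $Q\neq0$ when all variables have positive imaginary part. By Hurwitz's theorem the same holds for its top degree part. Hence the homogenization of $Q$ is hyperbolic in the direction $(\mathbf 1,0)$, where $\mathbf 1=(1,\dots,1)$. By G\aa rding's theorem \cite{Ga}, the set
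\[
\{z:\ Q(z+a\mathbf 1)\ne0\text{ for all }a\ge0\}
\]
is convex. By the second expression for $Q$, its part over $U$ is $\{v>-R(y)\}$. So $R$ is locally concave, which is \eqref{rr}.

\smallskip\noindent\textbf{Step 2.} Let $p_i=\p_{\kappa_i}\log S_{k-1}>0$ for $i>1$, and put
\[
\tau=\sum_{i>1} p_i\xi_i,\quad Y=\sum_{i>1} p_i\xi_i^2,\quad e=\frac{\dot\sigma_k}{\sigma_k},\quad
E=\ddot r+s\Big(\frac k{k-1}\tau^2+\frac{2k}NY\Big).
\]
The concavity of $S_{k-1}^{1/(k-1)}$ and \eqref{std} give $-(\log S_{k-1})^{\cdot\cdot}\ge\frac{\tau^2}{k-1}+\frac{2k}NY$. Differentiating $\sigma_k=sS_{k-1}$, we obtain
\[
-\frac{\ddot\sigma_k}{S_{k-1}}\ge E-2se\tau,\qquad \xi_1=\dot r-s\tau+se,\qquad \frac{\dot\sigma_k^2}{\sigma_kS_{k-1}}=se^2 .
\]
Here $0<s<N/k$ and $s\tau^2\le E$. By Young's inequality, it suffices to prove
\begin{equation}\label{goal}
(\dot r-s\tau)^2\le\gamma E
\end{equation}
with a constant $\gamma<2$ if $N\le k+5$, and $\gamma<1$ if $N<2k$.

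By \eqref{rr} and the Cauchy--Schwarz inequality, \eqref{goal} holds with
\[
\gamma=\frac{r+d}2+\frac{k-1}ks=\frac N{2k}+\Big(\frac12-\frac1k\Big)s\le\frac{N(k-1)}{k^2}.
\]
If $N\le k+5$, this is at most $9/5$. If $N<2k$, it settles the case $s\le s_0$ for some $s_0(N,k)>0$.

\smallskip\noindent\textbf{Step 3.} Let $s\ge s_0$ and $\mu=\kappa_k$. Then $\tau^2+Y\le CE$. Lemma \ref{alg} gives $c\mu^{k+1}\le c\Pi\le S_{k-1}\le\sigma_k/s_0$, so $\mu$ is as small as we wish. We also have
\begin{equation}\label{qi}
\frac1{p_i}-\kappa_i=\frac{\sigma_{k-1}(\kappa|1i)}{\sigma_{k-2}(\kappa|1i)}\le C\mu .
\end{equation}
Indeed, if the quotient is positive, then $(\kappa|1i)\in\Gamma_{k-1}$ and Lemma \ref{alg} applies. Now
\[
\dot r=-r\tau-\sum_{i>1}(1-\kappa_ip_i)\xi_i,\qquad
\sum_{i>1}\frac{(1-\kappa_ip_i)^2}{p_i}=kr+\sum_{i>1}\Big(\frac1{p_i}-\kappa_i\Big).
\]
Hence $r\ge-C\mu$, that is, $s\le1+C\mu$. If $r\le r_0<1$, we also get $\dot r^2\le C(r_0+\mu)E$. Since $s^2\tau^2\le\frac{k-1}ksE$, this proves \eqref{goal} with $\gamma<1$ when $r_0=r_0(N,k)$ and $\mu$ are small.

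It remains to treat $r_0\le r<1$. Let $\omega=S_{k+1}/S_{k-1}$ and $Z=\sum y_i\p_{y_i}=\sum\kappa_i(1-\kappa_i)\p_{\kappa_i}$. From $ZS_m=(m-S_1)S_m+(m+1)S_{m+1}$ we get
\[
Zr-r=kr^2-(k+1)\omega,\qquad Z\omega=(2+kr)\omega+(k+2)S_{k+2}/S_{k-1}.
\]
We have $|S_{k+1}|+|S_{k+2}|\le C\mu\Pi$ and $|\sigma_k(\kappa|1i)|\le C\mu\Pi/\hk_i$. By \eqref{qi}, $\xi_i^2\le C\hk_iY$. Therefore
\[
|\omega|+|Z\omega|\le C\mu,\qquad |\dot\omega|\le C\mu\Big(|\tau|+\sum_{i>1}|\xi_i|/\hk_i\Big)\le C\sqrt{\mu E}.
\]
The Hessian $\mathcal H=D_y^2r$ is nonnegative by \eqref{rr}, and
\begin{align*}
\mathcal H(y,\dot y)&=(Zr-r)^{\cdot}=2kr\dot r+O(\sqrt{\mu E}),\\
\mathcal H(y,y)&=Z(Zr-r)=2kr^2(1+kr)+O(\mu).
\end{align*}
The Cauchy--Schwarz inequality for $\mathcal H$ gives $|\dot r|\le\big(\frac12(r+\frac1k)\ddot r\big)^{1/2}+C\sqrt{\mu E}$. Finally, $r+s=1$ implies
\[
\frac12\Big(r+\frac1k\Big)+\frac{k-1}ks\le1-\frac1{2k}.
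\]
So \eqref{goal} holds with $\gamma=1-\frac1{2k}+C\sqrt\mu$.
\end{proof}

\subsection{Basic formulae}
Let $N,k,\delta$ be as in Lemma \ref{kato}. Note that $\delta\le 2k/N$ in both cases. Let $G^N\to\R^{N+1}$ be a smooth $k$-convex hypersurface, with second fundamental form $a=(a_{ij})=d\nu$, such that
\begin{equation}\label{eqG}
\sigma_k(\kappa)=\Psi(X),\qquad \Psi^{-1},\ \Psi,\ |D\Psi|,\ |D^2\Psi|\le K\ \text{ on }G .
\end{equation}
From now on $c,C$ denote positive constants depending only on $N,k,K$. By \eqref{std}, $\cA$ and $\cF$ are bounded below by $c$ and tend to infinity with $\kappa_1$.

Write $L=\sigma_k^{ij}\n_{ij}$ and $\langle\n f,\n g\rangle_L=\sigma_k^{ij}f_ig_j$. The tensor $\sigma_k^{ij}$ is divergence free \cite{Re}. The Gauss and Codazzi equations give, in a principal frame,
\begin{gather}
LX=-k\Psi\nu,\qquad L\nu=\n\Psi-\cA\nu,\label{Lnu}\\
\sum_i\sigma_k^{ii}a_{llii}=\n_{ll}\Psi-\sigma_k^{ij,rs}a_{ijl}a_{rsl}+k\Psi\kappa_l^2-\cA\kappa_l.\label{simons}
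\end{gather}

Put $w=\log\kappa_1$. This function is locally semiconvex. So it is twice differentiable almost everywhere, and the distribution $Lw$ dominates its pointwise value. In the spirit of Chou--Wang \cite{CW}, call an index $i$ \emph{small} if $|\kappa_i|\le\kappa_1/5$, and \emph{large} otherwise. Set $\delta_i=5/3$ for small $i$ and $\delta_i=\delta$ for large $i$.

\begin{lem}\label{jac}
There is an integer $l_0=l_0(N,k,K)>0$ such that, almost everywhere on $\{w>l_0\}$,
\begin{equation}\label{Lw}
Lw\ge\max\Big\{-\cA,\ \frac{\cA}{4k}+c_k\sigma_{k+1}\Big\}+\sum_i(\delta_i-1)\sigma_k^{ii}w_i^2,
\end{equation}
where $c_k=(k+1)(1+\frac1{2k})$. The same inequality holds for any $C^2$ function at a point of $\{w>l_0\}$ where it touches $w$ from above.
\end{lem}

\begin{proof}
The second assertion implies the first. Let $\varphi$ touch $\kappa_1$ from above at a point where $\kappa_1$ has multiplicity $m$. By \cite[Lemma 5]{BCD}, $a_{rsi}=\delta_{rs}\varphi_i$ for $r,s\le m$, and
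\[
\varphi_{ii}\ge a_{11ii}+2\sum_{r>m}\frac{a_{1ri}^2}{\kappa_1-\kappa_r}.
\]
Put $\xi_i=a_{ii1}$. We combine \eqref{simons} with $\n_{11}\Psi\ge-C\kappa_1$ and
\[
-\sigma_k^{ij,rs}a_{ij1}a_{rs1}=\sum_{i\ne j}\sigma_k^{ii,jj}(a_{ij1}^2-\xi_i\xi_j).
\]
Since $\sigma_k^{11}+(\kappa_1-\kappa_i)\sigma_k^{11,ii}=\sigma_k^{ii}$, we obtain
\[
L\varphi\ge k\Psi\kappa_1^2-\cA\kappa_1-C\kappa_1-\sum_{i\ne j}\sigma_k^{ii,jj}\xi_i\xi_j+2\sum_{i>m}\frac{\sigma_k^{ii}(\xi_i^2+\varphi_i^2)}{\kappa_1-\kappa_i}.
\]
The quantity $\sum\sigma_k^{ii}\xi_i=\n_1\Psi$ is bounded. If $m=1$ we apply Lemma \ref{kato}. If $m>1$, the Codazzi equation gives $\varphi_i=0$ for $i\le m$, and concavity gives $-\sum_{i\neq j}\sigma_k^{ii,jj}\xi_i\xi_j\ge-C$. Since $2\kappa_1/(\kappa_1-\kappa_i)\ge\delta_i$ for $i>m$, in both cases
\[
L\log\varphi\ge k\Psi\kappa_1-\cA-C+\sum_i(\delta_i-1)\sigma_k^{ii}(\log\varphi)_i^2 .
\]
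This gives the first bound when $\kappa_1$ is large. For the second, $\sigma_1\le(k-1)\kappa_1+N\kappa_k$ implies
\[
k\Psi\kappa_1-\cA-\frac{\cA}{2k}-c_k\sigma_{k+1}=\Psi\Big(k\kappa_1-\big(1+\tfrac1{2k}\big)\sigma_1\Big)\ge-C\kappa_k\ge-C\cA^{1/(k+1)},
\]
and $\cA$ is large when $\kappa_1$ is large.
\end{proof}

\section{Integral estimates for stable hypersurfaces}

In Sections 3--6 we assume \eqref{dim} and put $N=n+1$. Points of $\R^{N+1}$ are written $X=(x,t)\in\R^{n+1}\times\R$, and $\nu_t$ is the last component of $\nu$. We consider a sequence of smooth $k$-convex hypersurfaces $G_j$ with the following properties.
\begin{enumerate}
\item[(i)] $G_j$ is properly immersed in $\{|t|<T_j\}$, where $T_j\to\infty$. It lies in $\{|x|\le K\}$ and satisfies \eqref{eqG} for some $\Psi_j$.
\item[(ii)] The part of $G_j$ in any slab $\{t_0\le t\le t_0+1\}$ has area at most $K$.
\item[(iii)] $\int_{G_j}(\cA-K)\eta^2\le\int_{G_j}|\n\eta|_L^2$ for all compactly supported Lipschitz $\eta$.
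\item[(iv)] $\int_{G_j}|\nu_t|\to0$.
\end{enumerate}
These properties are invariant under translation in $t$. Our aim is the following estimate, which is completed in Section 5.

\begin{thm}\label{cyl}
There is $C=C(n,k,K)$ such that, for every $T$, we have $\kappa_1\le C$ on $G_j\cap\{|t|\le T\}$ for all large $j$.
\end{thm}

We first fix some constants. If $n\le k+4$, let $\delta=\frac12$ and $p_*=3$. Otherwise $N=k+6<2k$, and we take $\delta>1$ from Lemma \ref{kato} and $p_*=4$. Consider the quadratic forms
\begin{align*}
Q_d(u,v)&=\lambda(d-1)u^2+(pu+v)\big(\lambda u+\tfrac13v\big)-\tfrac14(pu+v)^2\\
&=\Big(\lambda(d-1+p)-\frac{p^2}4\Big)u^2+\Big(\lambda-\frac p6\Big)uv+\frac{v^2}{12}.
\end{align*}
When $\lambda=1$ and $p=p_*$, the form $Q_{5/3}$ is positive definite and $Q_\delta(1,0)>0$. Fix $\lambda\in(0,1)$ and $p\in(p_*,5)$ for which both properties persist. Then
\begin{equation}\label{p}
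p>2,\qquad p>n-k-1 .
\end{equation}

Let $P=4N$. For $s\in[1,2]$ and a large constant $\beta\ge P+k+1$, define
\[
\zeta=\zeta_s=s+|x|^2-\theta t^2,\qquad b=\beta\log\zeta,\qquad \cD=\cA+|\n w|_L^2+|\n b|_L^2 .
\]
We interpret $e^b$ as $0$ where $\zeta\le0$. All estimates below are uniform in $s$.

Since $k<N$, Lemma \ref{alg} gives $|\n t|_L^2\le\sigma_k^{NN}\le(1-c)\cF$. So we can fix $\theta\in(0,\frac12]$ such that, on $\{\zeta>0\}$,
\[
L\zeta=2\cF-2(1+\theta)|\n t|_L^2-k\Psi\p_\nu\zeta\ge c\cF-C.
\]
After increasing $l_0$, we have on $\{w>l_0,\ \zeta>0\}$
\begin{equation}\label{Lb}
Lb\ge c\beta\cF-\frac1\beta|\n b|_L^2,\qquad \sum_{i\text{ large}}\sigma_k^{ii}b_i^2\le\frac{C\beta^2\cA}{(\kappa_1\zeta)^2},
\end{equation}
with $c,C$ independent of $\beta$. Where $\kappa_1\zeta$ is bounded, so is $\kappa_1^{P+k-1}\zeta^{\beta-2}$. Hence, for every $\eps>0$,
\begin{equation}\label{large}
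\sum_{i\text{ large}}\sigma_k^{ii}b_i^2\le\eps\cA+C_{\eps,\beta}\,\kappa_1^{-P}e^{-b}.
\end{equation}

Integrals are taken over $G_j$, with $j$ so large that $G_j\cap\{\zeta_2\ge0\}$ is compact.

\begin{lem}\label{ssy}
If $\beta$ and $l_0$ are fixed sufficiently large, then
\begin{equation}\label{ssy1}
\int_{\{w>l_0\}}\cD\,e^{pw+b}\le C,
\end{equation}
and for every $m>l_0$,
\begin{equation}\label{ssy2}
\int_{\{w> m+1\}}\cD\,e^{pw+b}\le C\int_{\{m\le w\le m+1\}}\cD\,e^{pw+b}+Ce^{(p-P)m}.
\end{equation}
\end{lem}

\begin{proof}
Let $\bar w=\max\{w,l_0\}$, which is locally semiconvex. Let $\eta=\chi(w)e^{(p\bar w+b)/2}$, with $\chi$ chosen below. Property (iii) and integration by parts give $\int J\le0$, where
\[
J=\eta^2\big(\cA-K+\lambda L\bar w+\tfrac13Lb\big)+\big\langle\n\eta^2,\lambda\n\bar w+\tfrac13\n b\big\rangle_L-|\n\eta|_L^2 .
\]
Where $w>l_0$, $\chi=1$ and $\chi'=0$, inequalities \eqref{Lw} and \eqref{Lb} yield
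\[
J\ge e^{pw+b}\Big[(1-\lambda)\cA-K+\sum_i\sigma_k^{ii}\Big(Q_{\delta_i}(w_i,b_i)-\frac{b_i^2}{3\beta}\Big)\Big].
\]
Take $l_0$ so large that $(1-\lambda)\cA\ge2K$ on $\{w>l_0\}$. For large $\beta$, the last parenthesis is at least $c(w_i^2+b_i^2)$ if $i$ is small, and at least $c(w_i^2+b_i^2)-Cb_i^2$ if $i$ is large. By \eqref{large},
\[
J\ge c\,\cD e^{pw+b}-C\kappa_1^{p-P}.
\]

For \eqref{ssy1} take $\chi\equiv1$, use (ii), and note that $J\ge-C$ almost everywhere on $\{w\le l_0\}$. For \eqref{ssy2} let $\chi$ increase smoothly from $0$ to $1$ on $[m,m+1]$. On $\{m\le w\le m+1\}$ we have $J\ge-C\cD e^{pw+b}$, again by \eqref{Lw} and \eqref{Lb}.
\end{proof}

Let $D_l=\{|w-l|\le1\}$. We next show that on each fixed curvature scale, the integral of $\cA$ becomes uniformly distributed in $t$.

\begin{lem}\label{slab}
For each $l\ge l_0+2$ and each compact interval $I$,
\[
\limsup_{j\to\infty}\int_{D_l\cap\{t\in I\}}\cA\le Ce^{-pl}|I|,\qquad
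\lim_{j\to\infty}\int_{D_l\cap\{t\in I\}}|\n\nu_t|=0 .
\]
\end{lem}

\begin{proof}
Let $B_M=G_j\cap\{|t|\le M,\ w\le M\}$, with $M>l_0$. On this set $L$ is uniformly elliptic, with constants depending on $M$. For $k\ge2$, the Hessian of $\log\sigma_k$, as a function of symmetric matrices, is negative definite on $\Gamma_k$. Summing \eqref{simons} over its free index therefore gives
\[
L\sigma_1\ge c_M|\n a|^2-C_M\quad\text{on }B_{M+1}.
\]
Multiply by the square of a cut-off function of $(t,w)$ and integrate by parts. By \eqref{ssy1} and its translates, we get $\int_{B_M}|\n a|^2\le C_M$.

Let $F$ be a smooth, compactly supported, orthogonally invariant function of the matrix $a$. Let $\chi=\chi(t)$ be smooth with compact support. By the Codazzi equation,
\[
\n^2\nu_t=\n_{\n t}\,a-\nu_t\,a^2 .
\]
By (iv), $\nu_t\to0$ in $L^2$. Hence
\[
\int\chi F|\n\nu_t|^2=-\int\nu_t\operatorname{div}(\chi F\n\nu_t)\to0.
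\]
So $\int_{B_M}|\n\nu_t|^2\to0$ for each $M$, which proves the second assertion. Using $\Delta t=-\sigma_1\nu_t$, we also have
\[
\int\chi'F|\n t|^2=-\int\chi\Big(\langle DF,\n^2\nu_t+\nu_ta^2\rangle-F\sigma_1\nu_t\Big).
\]
One more integration by parts shows that the right side tends to $0$. As $|\n t|^2=1-\nu_t^2$, we get $\int\chi'F\to0$.

Take $F=\vartheta\cA$, where $0\le\vartheta\le1$ is an invariant cut-off which equals $1$ on $D_l$ and $0$ where $w\le l-2$. Push $F$ times the area measure forward to the $t$-axis. We have shown that every weak limit of these measures is a constant multiple of Lebesgue measure. By \eqref{ssy1}, the constant is at most $Ce^{-pl}$.
\end{proof}

\section{An integral inequality for $\sigma_{k+1}$}

The only unfavorable zero order term in the second bound of \eqref{Lw} is $\sigma_{k+1}$. The next lemma estimates its integral, with constants that do not depend on the ellipticity ratio of $L$. For a compactly supported Lipschitz function $f$, put
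\[
\|f\|=\int\big(\cA^{1/2}|\n f|_L+\cA|f|\big).
\]

\begin{lem}\label{sob}
Suppose that $f$ vanishes outside a compact set $D\subset D_l$, and let $\Lambda=e^l$. Then
\begin{equation}\label{sob1}
\Big|\int\sigma_{k+1}f\Big|\le C\Big(\Lambda^{n-k}\int_D\cA\Big)^{1/N}\|f\|.
\end{equation}
Moreover,
\begin{equation}\label{sob2}
\begin{aligned}
\Big|\int\sigma_{k+1}f\Big|\le{}& C\sup_{m\in\mathbb Z}\Big(\Lambda^{n-k}\int_{D\cap\{m\le\Lambda t\le m+1\}}\cA\Big)^{1/N}\|f\|\\
&+C_l\sup|f|\int_D\big(|\nu_t|+|\n\nu_t|\big).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Contract the volume form of $\R^{N+1}$ with $\nu$ and evaluate it on $dX+z\,d\nu$. The result is $\det(\mathrm{Id}+za)\,d\mathrm{vol}$. Comparing coefficients of $z^{k+1}$,
\[
\sigma_{k+1}\,d\mathrm{vol}=\sum\pm\,\nu_\alpha\,dX^I\wedge d\nu^J .
\]
The sum is over partitions $\{\alpha\}\cup I\cup J$ of the coordinate indices with $|I|=n-k$ and $|J|=k+1$. Fix one term. Put $h=\nu_\alpha f$ and
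\[
Y=(\Lambda X^I,\nu^J):G_j\to\R^N .
\]
Since $|\n\nu_\alpha|_L^2\le\cA$, we have $\|h\|\le2\|f\|$. Write $dY=dY^1\wedge\dots\wedge dY^N$, and let $\widehat{dY^r}$ be this product with $dY^r$ omitted. On $D$ we have
\begin{equation}\label{minor}
\begin{gathered}
|dY|\le C\Lambda^{n-k}\Pi\le C\Lambda^{n-k}\cA,\\
|dh\wedge\widehat{dY^r}|\le C\Lambda^{n-k}\sum_i\frac{\Pi}{\hk_i}|h_i|\le C\Lambda^{n-k}\cA^{1/2}|\n h|_L .
\end{gathered}
\end{equation}
To see the second line, evaluate the form on a principal frame. If a component of $\nu$ is omitted, the coefficient of $h_i$ consists of products of $k$ curvatures with distinct indices different from $i$. These are at most $C\Pi/\hk_i$. If a component of $\Lambda X$ is omitted, the coefficient is at most $C\Lambda^{n-k-1}\Pi$, and $\hk_i\le e\Lambda$. The last inequality in each line follows from Lemma \ref{alg}.

For regular values $y$ of $Y$, define
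\[
g(y)=\sum_{Y(z)=y}h(z)\operatorname{sign}\det DY(z).
\]
By the area formula, $\int g\varphi\,dy=\int h\,\varphi(Y)\,dY$ for bounded continuous $\varphi$. By Stokes' theorem,
\[
\int g\,\p_r\varphi\,dy=\pm\int\varphi(Y)\,dh\wedge\widehat{dY^r}\qquad\text{for }\varphi\in C_c^\infty(\R^N).
\]
So \eqref{minor} gives
\[
\|g\|_{L^1}+|Dg|(\R^N)\le C\Lambda^{n-k}\|f\|,\qquad |\{g\ne0\}|\le|Y(D)|\le C\Lambda^{n-k}\int_D\cA .
\]
H\"older's inequality and the embedding $BV\subset L^{N/(N-1)}$ now yield
\[
\Lambda^{n-k}\Big|\int h\,dX^I\wedge d\nu^J\Big|=\Big|\int g\,dy\Big|\le C|\{g\ne0\}|^{1/N}\Lambda^{n-k}\|f\| .
\]
This proves \eqref{sob1}.

For \eqref{sob2}, suppose first that $t$ is among the coordinates $X^I$, say $Y^1=\Lambda t$. Apply the same embedding on each slab $\{m<y^1<m+1\}$, and sum over $m$. This gives the first term. Now suppose that $t$ is not among them. We have $dX^\gamma(\n t)=-\nu_t\nu_\gamma$ for $\gamma\in I$, and $d\nu(\n t)=\n\nu_t$. Since $|\n t|^2=1-\nu_t^2$, it follows that $|dX^I\wedge d\nu^J|\le C_l(|\nu_t|+|\n\nu_t|)$ on $D$. This gives the second term.
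\end{proof}

\section{Global curvature estimates}

We first raise the exponent in \eqref{ssy1} from $p$ to $P=4N$.

\begin{prop}\label{LP}
For all large $j$ we have $\int_{G_j\cap\{|t|\le1\}}\kappa_1^P\le C$.
\end{prop}

\begin{proof}
Let $\eps>0$ be a small constant, chosen in Step 1. Call an integer $l$ \emph{$s$-good} for $G_j$ if
\begin{equation}\label{good}
\Big|\int\sigma_{k+1}f\Big|\le\eps\|f\|+e^{-(P+1)l}\sup|f|
\end{equation}
for every Lipschitz function $f$ vanishing outside $D_l\cap\{\zeta_s\ge0\}$.

For fixed $l$, only finitely many slabs occur in \eqref{sob2}. By Lemma \ref{slab}, the coefficient of $\|f\|$ there has upper limit at most $Ce^{(n-k-1-p)l/N}$ as $j\to\infty$, and the coefficient of $\sup|f|$ tends to $0$. By \eqref{p}, there is $l_1=l_1(\eps,n,k,K)\ge l_0+2$ such that
\begin{equation}\label{start}
\text{each fixed $l>l_1$ is $2$-good for all large $j$.}
\end{equation}

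\noindent\textbf{Step 1.} For an integer $m>l_1$, define
\[
\Phi(w)=Pw-2(P-2)\log\big(1+e^{(w-m)/2}\big),\qquad
\mathcal I(m,s)=\int_{\{w>l_0\}}\cD\,e^{\Phi(w)+b}.
\]
We claim that there are $\eps,m_*,C_0$, depending only on $n,k,K$, with the following property.
\begin{equation}\label{claim}
\text{If $m\ge m_*$ and every $l\in(l_1,2m]$ is $s$-good, then $\mathcal I(m,s)\le C_0$.}
\end{equation}

The function $\Phi$ satisfies
\[
2\le\Phi'\le P,\qquad 1-\tfrac12\Phi'\le\Phi''\le0,\qquad \big|\Phi-\min\{Pw,\ Pm+2(w-m)\}\big|\le C .
\]
By \eqref{Lw} and \eqref{Lb}, on $\{w>l_0\}$,
\begin{align*}
e^{-\Phi-b}L\,e^{\Phi+b}\ge{}&\Phi'\Big(\frac\cA{4k}+c_k\sigma_{k+1}\Big)\\
&+\sum_i\sigma_k^{ii}\Big[\big(\Phi''+(\delta_i-1)\Phi'\big)w_i^2+(\Phi'w_i+b_i)^2-\frac{b_i^2}\beta\Big].
\end{align*}
For small $i$ we have $\Phi''+\frac23\Phi'\ge1$. So the bracket is at least $c(w_i^2+b_i^2)$, provided $\beta$ was chosen large in terms of $P$. For large $i$, the total coefficient of $w_i^2$ is at least $\Phi'^2-\frac32\Phi'+1\ge2$. So the bracket is at least $c(w_i^2+b_i^2)-Cb_i^2$.

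The function $e^{\Phi(\bar w)+b}$ is semiconvex with compact support, so the integral of the pointwise value of $Le^{\Phi(\bar w)+b}$ is nonpositive. Using \eqref{large}, we obtain
\begin{equation}\label{I}
c\,\mathcal I\le C-\int_{\{w>l_0\}}\sigma_{k+1}\Phi'e^{\Phi+b}.
\end{equation}
Choose a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_{l\in\mathbb Z}\chi(w-l)=1$. Split the last integral by means of $f_l=\chi(w-l)\Phi'e^{\Phi+b}$.

The terms with $l\le l_1$ contribute at most $C(l_1)$.

For $l_1<l\le2m$ we have $\|f_l\|\le C\int_{D_l}\cD e^{\Phi+b}$ and $\sup f_l\le Ce^{Pl}$. By \eqref{good}, these terms contribute at most $C\eps\mathcal I+C$.

For $l>2m$ we use $|\sigma_{k+1}|\le C\cA$ and \eqref{ssy2}. These terms contribute at most
\begin{align*}
C\int_{\{w\ge2m\}}\cA\,e^{\Phi+b}&\le Ce^{(P-2)m-2(p-2)m}\int_{\{w> m+1\}}\cD\,e^{pw+b}\\
&\le Ce^{(P-2)m-2(p-2)m}\,e^{(p-P)m}(\mathcal I+1)=Ce^{-(p-2)m}(\mathcal I+1).
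\end{align*}

Now fix $\eps$ small. This determines $l_1$. Then take $m_*$ large. Since $\mathcal I$ is finite, \eqref{I} gives \eqref{claim}.

\smallskip\noindent\textbf{Step 2.} Let $m_i=2^im_0$ and $s_i=1+2^{-i}$, where $m_0\ge m_*$ is an integer to be chosen. Suppose that every $l\in(l_1,2m_i]$ is $s_i$-good, and let $2m_i<l\le4m_i$. On $D=D_l\cap\{\zeta_{s_{i+1}}\ge0\}$ we have $\zeta_{s_i}\ge2^{-i-1}$ and $w\ge m_i$. So the weight $e^{\Phi+b}$ in $\mathcal I(m_i,s_i)$ is at least $c\,2^{-\beta i}e^{Pm_i}$ on $D$. By \eqref{claim},
\[
e^{(n-k)l}\int_D\cA\le CC_0\,2^{\beta i}e^{(4(n-k)-P)m_i}\le CC_0\,2^{\beta i}e^{-2^im_0}.
\]
Choose $m_0$, depending only on $n,k,K$, so large that for every $i$ this makes the coefficient in \eqref{sob1} at most $\eps$. Then every $l\in(l_1,2m_{i+1}]$ is $s_{i+1}$-good.

By \eqref{start}, the hypothesis for $i=0$ holds for all large $j$. For each such $j$, induction gives $\mathcal I(m_i,s_i)\le C_0$ for all $i$. Let $i\to\infty$, and use $\cA\ge c$ and $\zeta\ge\frac12$ on $\{|t|\le1\}$.
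\end{proof}

\begin{proof}[Proof of Theorem \ref{cyl}]
By translation, it suffices to take $T=1$. Proposition \ref{LP} and its translates bound $a$ in $L^P$ on a fixed slab containing a unit neighborhood of $G_j\cap\{\zeta_1\ge0\}$.

It follows that there is $r_0=r_0(n,k,K)>0$ with the following property. Around each point $z$ near $\{\zeta_1\ge0\}$, the hypersurface is a graph over the tangent ball of radius $r_0$, on which $|\nu-\nu(z)|\le\frac1{12}$. Indeed, as long as it is a graph of slope at most $1$ over the ball of radius $r$, Morrey's inequality bounds the slope by $Cr^{1-N/P}$, so the graph can be continued. Compare Langer \cite{La}.

Choose a maximal set of such points $z_\alpha$ with mutual intrinsic distances at least $r=r_0/10$. Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_\alpha=\chi(|X-X(z_\alpha)|/r)$ on the graph around $z_\alpha$, and $\chi_\alpha=0$ elsewhere. These functions have bounded overlap. On a neighborhood of $\{\zeta_1\geq0\}$, the field
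\[
V=\sum\chi_\alpha\nu(z_\alpha)\Big/\sum\chi_\alpha
\]
is locally the restriction of an ambient map with bounded $C^2$ norm. Hence $|V-\nu|\le\frac1{12}$, $|\n V|\le C$ and $|LV|\le C\cF$. By \eqref{Lnu}, the function $v=|\nu-V|^2$ satisfies
\[
Lv\ge\cA-C\cF,\qquad |\n v|_L^2\le\tfrac1{18}\cA+C\cF .
\]

Consider the test function $w+b+3v$, where $b=\beta\log\zeta_1$ and $\beta\ge3$ is chosen anew. Suppose that $w>l_0$ at its maximum point. There $w$ is touched from above by a constant minus $b+3v$, so Lemma \ref{jac} applies with $w_i=-b_i-3v_i$. We have
\[
(\delta_i-1)w_i^2-\frac{b_i^2}\beta\ge
\begin{cases}-18v_i^2,& i\text{ small},\\ -18v_i^2-3b_i^2,& i\text{ large}.\end{cases}
\]
Together with \eqref{Lw} and \eqref{Lb}, this gives
\[
0\ge\Big(1-\frac{C\beta^2}{(\kappa_1\zeta_1)^2}\Big)\cA+(c\beta-C)\cF .
\]
For large $\beta$ we conclude that $\kappa_1\zeta_1\le C$ at the maximum point. So the test function is bounded above, and $\kappa_1\le C$ on $\{|t|\le1\}$.
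\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
After a translation, the constant sequence $G_j=\Sigma\times\R$ satisfies (i)--(iv). Apply Theorem \ref{cyl} and \eqref{std}.
\end{proof}

\section{The existence result}

Graphs $t=u(x)$ are oriented by $\nu=(Du,-1)/W$, where $W=\sqrt{1+|Du|^2}$. We use the following case of the existence theorem of Ivochkina \cite{Iv} and Lin--Trudinger \cite{LT2}.

\smallskip
\emph{Let $U\subset\R^N$ be a bounded domain with smooth $k$-convex boundary, $k<N$. Let $\Psi\in C^\infty(\overline U\times\R)$ satisfy $\Psi>0$, $\p_t\Psi\ge0$, and $\Psi(\cdot,0)<\sigma_k(\kappa(\p U))$ on $\p U$. If the equation $\sigma_k(\kappa[u])=\Psi(x,u)$ has a bounded $k$-convex subsolution, then it has a $k$-convex solution $u\in C^\infty(\overline U)$ with $u=0$ on $\p U$.}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1. The approximating graphs.} Extend $\psi$ to a smooth positive function on $\overline\Omega_+$. Fix $\chi\in C_c^\infty(\Omega_+)$ with $\chi\ge0$ and $\chi=1$ on $\overline\Omega_-$. Let $v\ge0$ be a smooth function on $\Omega_-$ which equals $1/\operatorname{dist}(\cdot,\p\Omega_-)$ near $\p\Omega_-$.

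At the boundary, the principal curvatures of the graph of $v$ tend to $(\kappa(\p\Omega_-),0)$. By \eqref{bar}, $\sigma_k^+(\kappa[v])\le(1+\frac1{2j})\psi$ near $\p\Omega_-$. Hence there are $\theta_j\in(0,1)$ and a nonnegative $\varphi_j\in C_c^\infty(\Omega_-)$ such that
\[
\sigma_k^+(\kappa[v])\le\theta_j\psi_j\ \text{ in }\Omega_-,\qquad\text{where }\psi_j=(1+\chi/j)\psi+\varphi_j .
\]

For $\eps_j>0$, solve on each component of $\Omega_+$
\[
\sigma_k(\kappa[u_j])=\Psi_j(x,u_j):=e^{\eps_j(u_j-1)}\psi_j(x),\qquad u_j=0\ \text{ on }\p\Omega_+ .
\]
The quoted theorem applies, because a large lower hemisphere, translated far down, gives a bounded subsolution. The graph of $u_j$ is mean convex, so $u_j<0$ in $\Omega_+$.

At a maximum point of $u_j-v$ in $\Omega_-$ we have $\kappa[v]\ge\kappa[u_j]$, and hence $e^{\eps_j(u_j-1)}\le\theta_j$. Therefore
\[
u_j\le v+1+\eps_j^{-1}\log\theta_j\quad\text{in }\Omega_- .
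\]
Choose $\eps_j\le j^{-3}$ so small that $u_j<-2j^2$ on the support of $\varphi_j$, and also at all points of $\Omega_-$ whose distance from $\p\Omega_-$ is at least $1/j$.

Divide $(-2j^2,0)$ into $j$ intervals of length $2j$. For one of them, with midpoint $t_j$, the set $\{|u_j-t_j|<j\}$ has measure at most $|\Omega_+|/j$. Let $G_j$ be the part of the graph of $u_j-t_j$ in $\{|t|<j\}$.

\smallskip\noindent\textbf{Step 2. Verification of (i)--(iv).} Near $G_j$ the right hand side equals $e^{\eps_j(t+t_j-1)}(1+\chi/j)\psi$, which converges smoothly to $\psi$. This gives (i). The integral $\int_{G_j}|\nu_t|$ is the measure of the projection of $G_j$, so (iv) holds.

For (ii), let $t_0\le-1$. Multiply $\operatorname{div}(Du_j/W)>0$ by $\min\{1,(u_j-t_0)_+\}$ and integrate. We get
\[
\int_{\{t_0\le u_j\le t_0+1\}}\frac{|Du_j|^2}W\le|\p\Omega_+|.
\]
So the area in a unit slab is at most $|\p\Omega_+|+|\Omega_+|$.

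By \eqref{Lnu}, the positive function $\phi=-\nu_t$ satisfies
\[
L\phi=-(\cA+\p_\nu\Psi_j)\phi-\p_t\Psi_j\le-(\cA+\p_\nu\Psi_j)\phi .
\]
Multiplying by $\eta^2/\phi$ and integrating by parts gives
\begin{equation}\label{stab}
\int_{G_j}(\cA+\p_\nu\Psi_j)\eta^2\le\int_{G_j}|\n\eta|_L^2 ,
\end{equation}
and hence (iii).

\smallskip\noindent\textbf{Step 3. The limit.} By Theorem \ref{cyl}, the curvatures of $G_j$ are locally uniformly bounded. The equation is then uniformly elliptic, and the Evans--Krylov and Schauder estimates bound all derivatives. By (ii), a subsequence converges smoothly near each point to finitely many $k$-convex sheets. On these, $\sigma_k=\psi$ and $\nu_t=0$.

We show that at most one sheet passes through each point $z$. Suppose otherwise. Since $G_j$ is embedded, the sheets through $z$ are tangent there. They are limits of ordered graphs over the common tangent plane, and consecutive graphs have opposite orientations.

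The epigraph $E_j=\{t>u_j-t_j\}$ cannot lie between two consecutive graphs. If it did, the two limit sheets would have mean curvatures at $z$ with nonpositive sum. So there are exactly two sheets, and $E_j$ lies on both sides of the gap between them. In particular $z\in\Omega_+\times\R$.

The unit vector field $(Du_j,-1)/W$ has positive divergence in $\Omega_+\times\R$. On both sheets it is the normal pointing into the gap. Integrate its divergence over the part of the gap above a tangent ball of radius $r$, and let $j\to\infty$. The limiting gap has height $O(r^2)$, so we obtain $0\le-cr^N+Cr^{N+1}$. This is false for small $r$.

Thus $E_j$ converges to a region with smooth embedded boundary, and $G_j$ converges smoothly to this boundary with multiplicity one. Since $\nu_t=0$, the region is $\Omega\times\R$ for some open set $\Omega$. By Step 1, $\Omega_-\subset\Omega\subset\Omega_+$. So $\Sigma=\p\Omega$ is a solution between the barriers.

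Finally, pass to the limit in \eqref{stab}. Use test functions $\eta(x)\chi_0(t/R)$ with $0\ne\chi_0\in C_c^\infty(\R)$, and let $R\to\infty$. This shows that $\Sigma$ is stable.
\end{proof}

\section{Nonexistence for $n\ge k+6$}

We construct a solution with one conical singular point, together with barriers that close in on it from both sides. The construction is modeled on the foliations around minimal cones in \cite{BDG} and the explicit barriers of De Philippis--Paolini \cite{DP}. The notation of this section is independent of Sections 3--6.

Let $q=n-k-3\ge3$. Write $X=(x,y)\in\R^{k+3}\times\R^{q+1}$, $\rho=|x|$ and $r=|y|$. Let $S_m(\tau)$ be the value of $\sigma_m$ on the vector $\kappa'(\tau)$ having $k+2$ entries equal to $1$ and $q$ entries equal to $-\tau$. For a hypersurface $\rho=\rho(r)$, oriented towards increasing $\rho$, put
\[
\tau=\frac{\rho\rho'}r,\qquad z=\frac{r\rho'}\rho,\qquad g(\tau)=\frac{S_k(\tau)}{\tau S_{k-1}(\tau)} .
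\]
Its principal curvatures are $(\rho^2+\tau^2r^2)^{-1/2}\big(\kappa'(\tau),-\rho\rho''/(1+\tau z)\big)$. Hence
\begin{equation}\label{rot}
(\rho^2+\tau^2r^2)^{k/2}\sigma_k=\tau S_{k-1}\Big(g-\frac1{1+\tau z}\,\frac{r\rho''}{\rho'}\Big).
\end{equation}

\subsection{An algebraic inequality}
The formulae for $\sum_i\kappa_i^a\,\p_i\sigma_m$, $a=0,1,2$, give
\begin{align*}
(1+\tau)S_k'&=kS_k-(q+3)S_{k-1},\\
-\tau(1+\tau)S_{k-1}'&=(3-q\tau)S_{k-1}-kS_k .
\end{align*}
This linear system shows that $S_k$ and $S_{k-1}$ have no common positive zero. It also gives
\begin{equation}\label{ric}
-\tau(1+\tau)g'=q+3-2g+(q+1-k)\tau g+k\tau g^2 .
\end{equation}

Let $\tau_0<\tau_*$ be the first positive zeros of $S_k$ and $S_{k-1}$. On $[0,\tau_*)$ we have $\kappa'(\tau)\in\Gamma_{k-1}$, and $\tau g$ decreases strictly from a positive value to $-\infty$. We claim that
\begin{equation}\label{t0}
\frac3q\le k\tau_0\le\frac{31}{20},\qquad \tau_*\le\frac{k+2}q .
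\end{equation}
The last inequality holds because $S_1>0$ on $[0,\tau_*)$. The first holds because $S_k$ is convex on $[0,\tau_0]$ and $S_k'(0)/S_k(0)=-qk/3$. For the remaining one we may take $q=3$, since $\tau_0$ is nonincreasing in $q$. With $u=k\tau$ and $\theta=1-1/k$, we then have
\[
\frac{S_k(\tau)}{S_k(0)}=1-u+\frac\theta4u^2-\frac{\theta(2\theta-1)}{60}u^3 .
\]
At $u=31/20$ this expression is increasing in $\theta\le1$ and negative at $\theta=1$. This proves \eqref{t0}.

Let $\Lambda=9/4$ and $M=(\Lambda+1)/(\Lambda-1)=13/5$. Define $\tau_1<\tau_0<\tau_2<\tau_*$ by $g(\tau_1)=\Lambda$ and $\tau_2g(\tau_2)=-\Lambda$. On $(\tau_1,\tau_2)$ consider the curve
\begin{equation}\label{curve}
z=\frac{\Lambda-g}{\Lambda+\tau g},\qquad\text{that is,}\qquad(1+\tau z)g=\Lambda(1-z).
\end{equation}
By \eqref{ric},
\[
\alpha:=\frac{d\log z}{d\log\tau}=M+\frac{\Lambda\,\mathcal E}{(\Lambda-g)(\Lambda+\tau g)},
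\]
where
\[
\mathcal E=(q-3)(1+\tau g)+\tfrac3{20}+\tfrac35g-\big(k-\tfrac25\big)\tau g+\big(k+\tfrac85\big)\tau g^2 .
\]

\begin{lem}\label{pos}
We have $\mathcal E>0$ on $[\tau_1,\tau_2]$.
\end{lem}

\begin{proof}
This is clear if $g\ge1$. If $0\le g\le1$, then $\tau\le\tau_0$, and \eqref{t0} gives
\[
\mathcal E\ge\tfrac3{20}+\tfrac35g-k\tau g(1-g)\ge\tfrac1{20}(3-19g+31g^2)>0.
\]
If $g<0$, put $u=-\tau g>0$. Then
\[
\mathcal E\ge(q-3)(1-u)+\tfrac3{20}+\frac u\tau\Big(\big(k+\tfrac85\big)u-\tfrac35\Big).
\]
For $u\le\frac12$, the last term is at least $-9/(100k\tau_0)\ge-3q/100$. So $\mathcal E\ge\frac{47}{100}(q-3)+\frac3{50}$. For $u\ge\frac12$, the last term is at least $(k+\frac25)u^2/\tau_*\ge\frac35qu^2$. Since $1-u+\frac35u^2>0$, we again get $\mathcal E>0$.
\end{proof}

\subsection{Barriers near the singular point}
For a function $v$ with $dv\neq0$, let $\mathsf S[v]$ be the $\sigma_k$ curvature of its level sets, oriented by $Dv$.

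\begin{lem}\label{model}
On a small ball $B_R\subset\R^{n+1}$ there is a continuous function $v_1$ with $v_1(0)=0$ and the following properties.
\begin{enumerate}
\item[(a)] Away from $0$, $v_1$ is smooth, $dv_1\ne0$, and $\mathsf S[v_1]-1$ has the sign of $v_1$.
\item[(b)] Away from $0$, its level sets are $k$-convex where $v_1\ge0$.
\item[(c)] Near $0$, the set $\{v_1<0\}$ is the image of $\{\rho^2<\tau_0r^2\}$ under a $C^1$ diffeomorphism tangent to the identity at $0$.
\end{enumerate}
\end{lem}

\begin{proof}
We first treat the homogeneous equation. By Lemma \ref{pos}, the map $\tau\mapsto z/\tau$ given by \eqref{curve} is an increasing diffeomorphism from $[\tau_1,\tau_2]$ onto the projective interval $[0,\infty]$. So the relation $z/\tau=r^2/\rho^2$ defines $\tau$ as a smooth function of $\omega=r^2/(\rho^2+r^2)\in[0,1]$. The equation
\[
d(\rho^2)=\tau\,d(r^2)
\]
then defines a smooth foliation of $\R^{n+1}\setminus\{0\}$. On its leaves, $\tau$ and $z$ have the meaning given above.

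Put $\ell=\rho^2-\tau_0r^2$. The cone $\{\ell=0\}$ is the leaf on which $\tau=\tau_0$ and $z=1$. The function $(\tau_0-\tau)/\ell$ is smooth and positive.

Along a leaf, $r\frac d{dr}\log(z/\tau)=2(1-z)$ and $\rho'^2=\tau z$. Hence $r\rho''/\rho'=(1-z)\frac{\alpha+1}{\alpha-1}$. By \eqref{rot} and \eqref{curve},
\[
(\rho^2+\tau^2r^2)^{k/2}\sigma_k=S_k(\tau)\Big(1-\frac1\Lambda\,\frac{\alpha+1}{\alpha-1}\Big).
\]
The last factor is positive, since $M<\alpha\le\infty$. So the $\sigma_k$ curvature of the leaves is $\ell$ times a smooth positive function. As $\kappa'(\tau)\in\Gamma_{k-1}$, the leaves are $k$-convex where $\ell>0$. The cone is $(k-1)$-convex.

The leaves are the level sets of a function $v_0=\ell\,|X|^{2\gamma}e^{\varphi(\omega)}$. Indeed, $v_0$ is constant on the leaves provided
\[
\frac{\rho^2-\tau r^2}{|X|^2}\,\varphi'(\omega)=|X|^2\frac{\tau_0-\tau}\ell-\gamma(1+\tau).
\]
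Both sides are functions of $\omega$. The coefficient of $\varphi'$ vanishes only on the cone, and only to first order. Choose $\gamma>0$ so that the right side vanishes there. Then $\varphi$ is smooth on $[0,1]$, and $dv_0\ne0$ away from $0$.

Next we perturb the cone. By \eqref{rot}, with dots denoting $r\frac d{dr}$, the equation $\sigma_k=1$ becomes
\[
\dot\tau=\tau(z-1+\mathcal G),\qquad\dot z=z(1-z+\mathcal G),\qquad\dot r=r,
\]
where
\[
\mathcal G=(1+\tau z)\Big(g-\frac{r^k(\tau/z+\tau^2)^{k/2}}{\tau S_{k-1}}\Big).
\]
Consider the equilibrium $(\tau,z,r)=(\tau_0,1,0)$. By \eqref{ric}, its eigenvalues are $1$ and the two roots of $\mu^2+(q+4)\mu+2(q+3)$, which are negative. The unstable manifold is a smooth curve parametrized by $r$. It gives a solution $\rho=\sqrt{\tau_0}\,r\,f(r)$ of $\sigma_k=1$, with $f$ smooth up to $r=0$ and $f(0)=1$. The map
\[
\Xi(x,y)=\big(f\big(|X|/\sqrt{1+\tau_0}\big)\,x,\ y\big)
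\]
takes the cone to this solution. Put $v_1=v_0\circ\Xi^{-1}$. Then (c) holds.

Near $\mathbb S^n$, the maps $X\mapsto\lambda^{-1}\Xi(\lambda X)$ depend smoothly on $\lambda\ge0$ and reduce to the identity at $\lambda=0$. Hence
\[
(\lambda,\vartheta)\longmapsto\lambda^k\big(\mathsf S[v_1](\Xi(\lambda\vartheta))-1\big),\qquad\vartheta\in\mathbb S^n,
\]
is smooth up to $\lambda=0$. It vanishes where $\ell(\vartheta)=0$. Its quotient by $\ell(\vartheta)$ is therefore smooth. This quotient is positive at $\lambda=0$, and so also for small $\lambda$. This proves (a). By continuity, the level sets remain $(k-1)$-convex where $\ell(\vartheta)\ge0$. Since $\mathsf S[v_1]\ge1$ there, (b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
For small $R$, the $k$-convex hypersurface $\{v_1=0\}\setminus\{0\}$ meets $\p B_{R/2}$ transversally. We round the corner of $\{v_1<0\}\cap B_{R/2}$, keeping $k$-convexity, as follows.

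If $d$ is the signed distance to a $k$-convex hypersurface and $A$ is large, then near the corner the Hessian of $e^{Ad}-1$ has eigenvalues in $\Gamma_{k+1}$. A regularized maximum of the two defining functions has the same property, by convexity of the corresponding cone of matrices. The restriction of such a Hessian to a hyperplane has eigenvalues in $\Gamma_k$. Thus we obtain a bounded open set $\Omega_0$ which agrees with $\{v_1<0\}$ in $B_{R/3}$, and whose boundary is smooth and $k$-convex away from $0$.

By a partition of unity, there is a continuous function $v$ on $\R^{n+1}$, smooth away from $0$, such that
\[
\Omega_0=\{v<0\},\qquad\p\Omega_0=\{v=0\},\qquad dv\ne0\ \text{ on }\p\Omega_0\setminus\{0\}.
\]
We may take $v=v_1$ in $B_{R/4}$ and $v=1$ outside a compact set. Fix $s_0>0$ so small that on $\{|v|\le s_0\}\setminus B_{R/8}$ we have $dv\ne0$, the level sets are $k$-convex, and $\mathsf S[v]>s_0$.

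Let $\chi\in C_c^\infty(B_{R/4})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{R/8}$. Define
\[
\Omega_\pm=\{v<\pm s_0\},\qquad \psi=\chi+(1-\chi)(\mathsf S[v]-v).
\]
Then $\psi$ is smooth and positive on $\{|v|\le s_0\}$. The function
\[
\mathsf S[v]-\psi=\chi(\mathsf S[v]-1)+(1-\chi)v
\]
has the sign of $v$ away from $0$. In particular, \eqref{bar} holds with strict inequalities.

Suppose that $\Sigma=\p\Omega$ is a solution between these barriers. If $\max_{\overline\Omega}v>0$, then a positive level set of $v$ touches $\Sigma$ from outside. At the point of contact $\psi\ge\mathsf S[v]$, a contradiction. If $\min_{\R^{n+1}\setminus\Omega}v<0$, then a negative level set touches $\Sigma$ from inside. There $\mathsf S[v]\ge\psi$, again a contradiction. Hence $\Omega_0\subset\Omega\subset\overline\Omega_0$. By Lemma \ref{model}(c), $\Sigma$ is not smooth at $0$. This contradiction proves the theorem. \qed

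\begin{rem}
For $n=k+5$, the choice \eqref{p} requires $\delta>1$, and this is the only use of $k\ge7$. We do not know whether Theorem \ref{T1} holds for $n=k+5$ and $2\le k\le6$. The proof also uses that $\psi$ is independent of $\nu$ and that $\sigma_k^{ij}$ is divergence free. It therefore does not cover normal-dependent data or the general warped products of \cite{CLW}.
\end{rem}

\end{document}
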